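# Preduals of II₁ factors that do not contain their squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a II₁ factor $M$ with separable predual such that $L^1(M^s)$ is isomorphic to a Banach subspace of $L^1(M^t)$ only when $s\le t$. In particular, $L^1(M)$ has no subspace isomorphic to $L^1(M)\oplus L^1(M)$.

## 1. Introduction

Banach asked whether every infinite-dimensional Banach space is isomorphic to its square. The answer is negative [BP60, Se60], but most classical spaces do have this property, and Pełczyński's decomposition method depends on it. That method also drives the linear classification of von Neumann algebras [CS89, Ar96, Pi21] and of their preduals $L^1(M)$. For instance, Haagerup, Rosenthal and Sukochev [HRS03] used it to prove that the free group factors have isomorphic preduals.

The same memoir determined all Banach space embeddings between separable preduals of hyperfinite semifinite algebras. Known obstructions to embedding $L^1(M)$ into $L^1(N)$ come from the type [HRS03, HS26], from injectivity [GH26] and from the flow of weights [GHZ26]. None of these distinguishes a II₁ factor from its amplifications $M^t$. They therefore leave open the embedding form of the square problem: *does the predual of a II₁ factor always contain a copy of its own square?* It clearly does when the fundamental group is non-trivial. We show that in general it does not.

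**Theorem 1.1.** *There is a free ergodic probability measure preserving action $\mathbb F_\infty\curvearrowright(X,\mu)$ such that $M=L^\infty(X)\rtimes\mathbb F_\infty$ has the following property. For $s,t>0$, the space $L^1(M^s)$ is isomorphic to a subspace of $L^1(M^t)$ if and only if $s\le t$. Moreover:*

1. *$L^1(M)\oplus L^1(M)$ is not isomorphic to a subspace of $L^1(M)$;*
2. *$L^1(M)$ is the direct sum of two closed subspaces, neither of which contains a copy of $L^1(M)$;*
3. *if $s<t$, there is no normal linear surjection from $M^s$ onto $M^t$.*

The embeddings here are arbitrary: they need not be completely bounded or have complemented range. Part (2) contrasts with the theorem of Enflo and Starbird [ES79] that in every decomposition of $L^1[0,1]$ into two summands, one summand contains $L^1[0,1]$.

To prove Theorem 1.1, we restrict an operator $T$ on $L^1(M)$ to the subspaces $L^1(X)u_g$ and split each restriction into an atomic and a diffuse part, following Kalton's analysis of operators on $L^1[0,1]$ [Ka78]. The atomic parts come from embeddings of $L^\infty(X)$ into amplifications of $M$. For a sufficiently rigid action, only the trivial embedding survives averaging over $g$. On average, $T$ is then a combination of Schur multipliers, translations and the transpose (Theorem 3.2). The analysis of rows and columns in this step is modelled on that of Arazy and Lindenstrauss [AL75] for Schatten classes.

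After a small perturbation, $T$ thus has a *symbol* in the $L^2$-space of a finite von Neumann algebra. The symbol of a map from a larger space to a smaller one has a kernel. We turn this kernel into vectors on which $T$ is small, and a fourth moment estimate keeps their $L^1$-norms away from zero (Theorem 3.4).

The rigid action (Theorem 3.7) is built by the scheme of Popa and Vaes [PV10], see also [Ga08, Tö06]. Relative property (T) leaves countably many candidates for an embedding, and generic new generators eliminate them. Here the candidates include non-injective point maps. For other II₁ factors with few self-embeddings, see [PV22].

Section 2 defines the symbol, Section 3 proves the main results, and Section 4 discusses their limits.

## 2. The symbol of an operator on $L^1(M)$

Let a countably infinite group $\Gamma$ act freely, ergodically and preserving the measure on a standard probability space $(X,\mu)$. Put $A=L^\infty(X)$, $M=A\rtimes\Gamma$, $L^p=L^p(M,\tau)$ and $(\xi|\eta)=\tau(\xi\eta^*)$. Write $\sigma_g(a)=u_gau_g^*=a\circ g^{-1}$. The *transpose* is the linear anti-automorphism $J(au_g)=u_g^*a$ of $M$. It is isometric on every $L^p$.

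Fix increasing finite partitions of unity $\mathcal P_n$ that generate $A$. Let $k_n=\sum_{e\in\mathcal P_n}\varepsilon_ee$, with independent random signs $\varepsilon_e$, and write $\mathbb E$ for the average over signs.

We use the noncommutative little Grothendieck inequality in its normal form.

**Theorem 2.1** ([Ha85]). *Let $H$ be a Hilbert space, $N$ a von Neumann algebra and $\Lambda:H\to N_*$ a bounded linear map. There is $\varphi\in N_*^+$ such that $|\langle\Lambda\xi,y\rangle|^2\le\|\xi\|^2\varphi(y^*y+yy^*)$ for all $\xi\in H$ and $y\in N$.*

### 2.1. Maps from $A$ to $L^1$ as functionals

A *bimodule* will mean a Hilbert $M$–$A$-bimodule. It is *finite* if it has finite dimension over $M$.

The separately normal functionals on $A\otimes_{\min}M$ form a closed subspace of the dual, invariant under left and right multiplication. This subspace is therefore the predual of a direct summand $\mathcal N$ of the bidual. The unital normal representations of $\mathcal N$ are exactly the bimodules. We view $M$ inside $\mathcal N$ as $1\otimes M$.

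We identify $\Phi\in\mathcal N_*$ with the map $\Phi:A\to L^1$ given by $\langle\Phi,a\otimes y\rangle=\tau(\Phi(a)y)$. Sums $\sum_e e\otimes y_e$ over finite partitions of unity $\mathcal P\subset A$ are dense in $A\otimes_{\min}M$, so
$$\|\Phi\|=\sup_{\mathcal P}\sum_{e\in\mathcal P}\|\Phi(e)\|_1.\tag{2.1}$$
Every weak\*-to-weak continuous linear map $A\to L^1$ for which this supremum is finite belongs to $\mathcal N_*$. Note that $\|\Phi(a)\|_1\le\|\Phi\|\,\|a\|$.

For $x,x'\in\mathcal N$, define $x\Phi x'$ by $\langle x\Phi x',y\rangle=\langle\Phi,x'yx\rangle$. If $x,x'\in M$, this is the map $a\mapsto x\Phi(a)x'$.

Let $z_0\in\mathcal N$ be the central support of the bimodule $L^2$, and let $z_f$ be the supremum of the central supports of the finite bimodules. Put
$$z_1=z_f-z_0,\qquad z_2=1-z_f.$$
The automorphism $\sigma_g\otimes\mathrm{id}$ extends to an automorphism $\alpha_g$ of $\mathcal N$. It fixes $z_f$. It also fixes $z_0$, being implemented on $L^2$ by right multiplication by $u_g^*$.

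**Lemma 2.2.** *The projections $q_n=\sum_{e\in\mathcal P_n}e\otimes e$ decrease to a projection $E_1\le z_0$ that does not depend on the choice of $(\mathcal P_n)$. Put $E_s=u_sE_1u_s^*$. Then, for $g,s,t\in\Gamma$ and $\Phi\in\mathcal N_*$:*

1. *$\sum_sE_s=z_0$ and $\alpha_g(E_s)=E_{sg^{-1}}$;*
2. *there is $c\in L^1(A)$ with $(E_s\Phi E_t)(a)=u_s\,ac\,u_t^*$ for all $a\in A$;*
3. *$E_s(J\circ\Phi)E_t=J\circ(E_t\Phi E_s)$.*

*Proof.* In any bimodule, $E_1$ is the projection onto the $A$-central vectors. If $\xi$ is such a vector, then $y\mapsto(y\xi|\xi)$ is normal and $A$-central. As $A$ is maximal abelian, it equals $\tau(\,\cdot\,D)$ for some $D\in L^1(A)_+$. So $\xi$ generates the same bimodule as $D^{1/2}\in L^2$, and $E_1\le z_0$.

On $L^2$, the range of $E_s$ is $u_sL^2(A)$, which gives (1). The map $z_0\Phi$ is a norm convergent sum of maps $a\mapsto\xi a\eta^*$ with $\xi,\eta\in L^2$. Passing to $E_s\Phi E_t$ replaces $\xi,\eta$ by $E_s\xi,E_t\eta$, which gives (2). Finally, $\mathrm{id}\otimes J$ extends to an anti-automorphism of $\mathcal N$ that fixes each $q_n$, and hence each $E_s$. This gives (3). ∎

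The next lemma is a form of Popa's intertwining argument [Po06b].

**Lemma 2.3.** *If $\Phi\in z_2\mathcal N_*$, then $\mathbb E\|\Phi(k_n)\|_1\to0$.*

*Proof.* By linearity and approximation, we may assume that $\Phi$ is a positive functional. After replacing it by $r\Phi r$, for a spectral projection $r$ of $\Phi(1)$, we may also assume that $\Phi(1)\in M$.

Let $(\mathcal H,\xi)$ be the GNS bimodule. The map $V:L^2\to\mathcal H$, $Vy=y\xi$, is bounded and $M$-linear. For $a\in A$ acting on $\mathcal H$, the operator $V^*aV$ is right multiplication by $\Phi(a)$. Let $\operatorname{Tr}$ be the canonical trace on $M'\cap B(\mathcal H)$, and put $\Theta_n=\sum_{e\in\mathcal P_n}eVV^*e$. Then
$$\operatorname{Tr}(\Theta_n^2)=\sum_{e\in\mathcal P_n}\|\Phi(e)\|_2^2=\mathbb E\|\Phi(k_n)\|_2^2.$$
The $\Theta_n$ are the images of $VV^*$ under a decreasing sequence of orthogonal projections in $L^2(\operatorname{Tr})$. They converge to a positive operator that commutes with $A$. If this limit were nonzero, one of its spectral projections would give a nonzero finite sub-bimodule of $\mathcal H$. This is impossible since $z_f\Phi=0$. ∎

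### 2.2. Schur multipliers and the symbol algebra

Let $\mathcal B$ be the algebra of bounded $A$-bimodule maps on $L^1$. Each $m\in\mathcal B$ has the form $m(au_g)=m_gau_g$, with $m_g\in A$ and $\|m_g\|\le\|m\|$. In particular, $m$ is bounded on $L^2$. Its adjoint there is $CmC\in\mathcal B$, where $C\xi=J(\xi^*)$. So $\mathcal B$ is a commutative $*$-algebra. Put $\phi_m(g)=\tau(m_g)$.

**Lemma 2.4.** *The function $\phi_m$ is weakly almost periodic on $\Gamma$.*

*Proof.* Let $F\subset\Gamma$ be finite. By freeness, $X$ is, up to a null set, a countable disjoint union of sets $W$ whose translates $sW$, $s\in F$, are disjoint. For each $W$, the elements $u_s1_Wu_t^*$, $s,t\in F$, are matrix units. Testing $m$ on their span gives, for scalar matrices $\xi$ and $\eta$,
$$\Big|\sum_{s,t\in F}\xi_{st}\overline{\eta_{st}}\int_{sW}m_{st^{-1}}\,d\mu\Big|\le\mu(W)\,\|m\|\,\|\xi\|_{S^1}\|\eta\|_\infty .$$
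Summing over $W$ shows that $[\phi_m(st^{-1})]$ is a Schur multiplier of norm at most $\|m\|$. Hence $\phi_m(st^{-1})=(\xi_s|\eta_t)$ for bounded families in a Hilbert space [Pi01, Chapter 5]. Grothendieck's double limit criterion now applies. ∎

The weakly almost periodic functions carry a unique invariant mean. It is invariant under both translations and inversion, and it vanishes on finitely supported functions. It sends a coefficient $(\kappa_g\xi|\eta)$ of a unitary representation to $(P\xi|\eta)$, where $P$ projects onto the invariant vectors. Fix an extension $\mathfrak m$ of this mean to a state on $\ell^\infty(\Gamma)$, and put $\omega(m)=\mathfrak m(\phi_m)$.

The group $\mathbb G=(\Gamma\times\Gamma)\rtimes\{1,j\}$, where $j$ is the flip, acts on each $L^p$ by
$$U_{(s,t)}\xi=u_s\xi u_t^*,\qquad U_j=J.$$
It normalizes $\mathcal B$ and preserves $\omega$. Let $B$ be the abelian von Neumann algebra given by the GNS construction for $(\mathcal B,\omega)$. The *symbol algebra* is the finite von Neumann algebra $\mathcal D=B\rtimes\mathbb G$, with its canonical trace $\operatorname{tr}$.

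Let $\mathcal D_0$ be the algebraic crossed product, consisting of finite sums $\sum_hU_hm_h$ with $m_h\in\mathcal B$. It acts on $L^1$ and on $L^2$, and it maps onto a weakly dense $*$-subalgebra of $\mathcal D$. For $d\in\mathcal D_0$, we write $\|d\|_{\mathcal D}$ and $\|d\|_{\operatorname{tr}}$ for the operator norm and the $2$-norm of its image in $\mathcal D$.

Finally, let $\Omega=\{ku_g: k\in\mathcal U(A),\ g\in\Gamma\}$, and fix a free ultrafilter $\mathcal V$ on $\mathbb N$. We define a mean on the bounded functions on $\Omega$ by
$$\mathbf E_uf(u)=\mathfrak m_g\lim_{n\to\mathcal V}\mathbb E f(k_nu_g).$$

### 2.3. The symbol

For $T\in B(L^1)$ and $g\in\Gamma$, put $T_g(a)=T(au_g)$. By (2.1), $T_g\in\mathcal N_*$.

**Lemma 2.5.** *Let $T\in B(L^1)$. There is $\Delta(T)\in\mathcal B$ with $\Delta(T)_g=E_1T_gE_{g^{-1}}$ as maps on $A$, for all $g$. For $m,m'\in\mathcal B$ and $h\in\mathbb G$,*
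$$\Delta(mTm')=m\Delta(T)m',\qquad\Delta(U_h^{-1}TU_h)=U_h^{-1}\Delta(T)U_h,\qquad\mathbf E_u(Tu|u)=\omega(\Delta(T)).$$

*Proof.* Put $\Delta_n(T)\xi=\sum_{e,f\in\mathcal P_n}eT(e\xi f)f$. This is an average over signs of operators of norm $\|T\|$. We have
$$\Delta_n(T)(au_g)=\big(q_nT_g\alpha_g(q_n)\big)(a)\longrightarrow(E_1T_gE_{g^{-1}})(a)\quad\text{in }L^1.$$
So $\Delta_n(T)$ converges strongly. By Lemma 2.2(2), its limit $\Delta(T)$ is an $A$-bimodule map.

The first identity holds for each $\Delta_n$. The limit is unchanged if we use any other generating sequences of partitions on the left and on the right, and this gives the second identity. The third follows from
$$\mathbb E\big(T(k_nu_g)\,|\,k_nu_g\big)=\langle T_g,u_g^*q_n\rangle\longrightarrow\langle T_g,E_{g^{-1}}u_g^*E_1\rangle=\phi_{\Delta(T)}(g).\qquad∎$$

If $h\ne1$, then $\Delta(U_h)$ vanishes on $Au_g$ for all but at most one $g$. Hence $\omega(\Delta(d))=\operatorname{tr}(d)$ for $d\in\mathcal D_0$, and so
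$$\mathbf E_u\|d(u)\|_2^2=\|d\|_{\operatorname{tr}}^2.\tag{2.2}$$

Define the *Fourier coefficients* of $T$ by $\widehat T(h)=\Delta(U_h^{-1}T)$. By Lemma 2.2, the value of $U_h\widehat T(h)$ at $au_g$ is $(E_sT_gE_{tg^{-1}})(a)$ if $h=(s,t)$. It is $(E_{sg^{-1}}T_gE_t)(a)$ if $h=(s,t)j$.

For a finite set $F\subset\Gamma$, put $E_F=\sum_{s\in F}E_s$ and
$$T^F=\sum_{h\in(F\times F)\cup(F\times F)j}U_h\widehat T(h)\in\mathcal D_0.$$
Then, for all $a\in A$ and $g\in\Gamma$,
$$T^F(au_g)=\big(E_FT_gE_{Fg^{-1}}+E_{Fg^{-1}}T_gE_F\big)(a).\tag{2.3}$$

**Proposition 2.6.** *If $T$ is bounded on both $L^1$ and $L^2$, then $\operatorname{sym}(T)=\sum_hU_h\widehat T(h)$ converges in $L^2(\mathcal D)$. Moreover, $\|T^F\|_{\operatorname{tr}}\le\|\operatorname{sym}(T)\|_{\operatorname{tr}}$, and $\operatorname{sym}(dTd')=d\operatorname{sym}(T)d'$ for $d,d'\in\mathcal D_0$.*

*Proof.* The terms $U_h\widehat T(h)$ are orthogonal in $L^2(\mathcal D)$. By Lemma 2.5 and (2.2),
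$$\|T^F\|_{\operatorname{tr}}^2=\omega\big(\Delta((T^F)^*T)\big)=\mathbf E_u(Tu\,|\,T^Fu)\le\|T\|_{2\to2}\|T^F\|_{\operatorname{tr}}.$$
This proves convergence and the inequality. It suffices to check the last identity when $d,d'$ belong to $\mathcal B$ or are of the form $U_h$. There it follows from the first two identities of Lemma 2.5. ∎

## 3. Main results

### 3.1. Main technical result

**Definition 3.1.** The action is *solitary* if the following holds. For every nonzero projection $p\in\mathbb M_\ell(M)$ and every unital normal $*$-homomorphism $\theta:M\to p\mathbb M_\ell(M)p$, there is a nonzero $v\in p\mathbb M_{\ell,1}(M)$ with $\theta(a)v=va$ for all $a\in A$.

In this subsection and the next, we assume that $\Gamma$ is a free group and that the action is solitary.

**Theorem 3.2.** *For every $T\in B(L^1)$, we have $\mathbf E_u\|Tu-T^Fu\|_1\to0$ as $F$ increases to $\Gamma$.*

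The hypotheses enter only through the following lemma.

**Lemma 3.3.** *The center of $z_1\mathcal N$ has no $\alpha$-invariant normal state.*

*Proof.* Suppose that $\nu$ is such a state, with support $z\le z_1$. Represent $z\mathcal N$ in standard form on $\mathcal H$, and let $W_g$ be the canonical implementation of $\alpha_g$. Then $W_g$ belongs to the semifinite factor $\mathcal M=M'\cap B(\mathcal H)$. We denote the canonical trace of $\mathcal M$ by $\operatorname{Tr}$.

Put $\mathcal C=(z\mathcal N)'\subset\mathcal M$. Since $z\le z_f$, every nonzero sub-bimodule of $\mathcal H$ contains a nonzero finite one. So $\operatorname{Tr}$ is semifinite on $\mathcal C$. Write $\operatorname{Tr}|_{\mathcal C}=\nu\circ\operatorname{ctr}$, where $\operatorname{ctr}$ is an extended center-valued trace. The automorphisms $\operatorname{Ad}W_g$ of $\mathcal C$ preserve $\operatorname{Tr}$ and $\nu$, so $\operatorname{ctr}$ is equivariant.

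There is a nonzero projection $q\in\mathcal C$ such that $\operatorname{ctr}(q)$ is bounded and invariant.

- If $\mathcal C$ has a nonzero type I part, take an abelian projection whose central support is that part. Any two such projections are equivalent, so its center-valued trace is invariant. Cut it by a spectral projection of this trace to make the trace bounded.
- If $\mathcal C$ is of type II, take $q$ with $\operatorname{ctr}(q)=\min(1,\operatorname{ctr}(1))$.

Thus $\operatorname{Tr}(q)<\infty$, and $W_gqW_g^*$ is equivalent to $q$ in $\mathcal C$ for every $g$. For each free generator $c$ of $\Gamma$, multiply $W_cq$ by a partial isometry in $\mathcal C$ to get a unitary of $q\mathcal Mq$ that implements $\sigma_c$ on $Aq$. These unitaries extend to a representation of $\Gamma$.

Identify the left $M$-module $q\mathcal H$ with $\mathbb M_{1,\ell}(L^2)p$, for a projection $p\in\mathbb M_\ell(M)$. We obtain a covariant representation $\theta$ of $(A,\Gamma)$ in $p\mathbb M_\ell(M)p$, with $A$ acting on $q\mathcal H$ by $\xi\mapsto\xi\theta(a)$. As the action is ergodic and free, $\theta$ preserves normalized traces. It therefore extends normally to $M$.

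Take $v$ as in Definition 3.1. Then $\xi\mapsto\xi v$ is a nonzero bimodule map $q\mathcal H\to L^2$. This contradicts $zz_0=0$. ∎

*Proof of Theorem 3.2.* Let $e\in A$ be a projection and let $(\lambda_g)$ be finitely supported scalars. By the Cauchy–Schwarz inequality,
$$\Big\|e\sum_g\lambda_gu_g\Big\|_1\le\tau(e)\|\lambda\|_2,\qquad\Big\|\sum_g\lambda_gu_ge\Big\|_1\le\tau(e)\|\lambda\|_2.$$
Note that $(T_g\circ\alpha_g)(a)=T(u_ga)$. By (2.1), both $\delta_g\mapsto T_g$ and $\delta_g\mapsto T_g\circ\alpha_g$ extend to bounded maps $\ell^2(\Gamma)\to\mathcal N_*$. Theorem 2.1 gives $\varphi\in\mathcal N_*^+$ such that
$$\|rT_gr\|^2\le\min\{\varphi(r),\varphi(\alpha_g^{-1}(r))\}\tag{3.1}$$
for every $g\in\Gamma$ and every projection $r\in\mathcal N$. We estimate the three parts $z_iT_g$ separately.

*The part $z_2T_g$.* By Lemma 2.3, $\mathbb E\|(z_2T_g)(k_n)\|_1\to0$ for every $g$.

*The part $z_1T_g$.* Let $\mathcal Z$ be the center of $z_1\mathcal N$, and let $\kappa$ be the Koopman representation of $\alpha$ on $L^2(\mathcal Z)$. By Lemma 3.3, $\kappa$ has no nonzero invariant vector. Let $\zeta\ge0$ be the vector representing $\varphi|_{\mathcal Z}$, so that $\kappa_g\zeta$ represents $\varphi\circ\alpha_g^{-1}$.

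Let $r\in\mathcal Z$ be the projection $\{\zeta\le\kappa_g\zeta\}$. Applying (3.1) to $r$ and to $z_1-r$ gives
$$\|z_1T_g\|\le\varphi(r)^{1/2}+\varphi(\alpha_g^{-1}(z_1-r))^{1/2}\le2(\kappa_g\zeta|\zeta)^{1/2}.$$
Since $\mathfrak m_g(\kappa_g\zeta|\zeta)=0$, we get $\mathfrak m_g\|z_1T_g\|=0$.

*The part $z_0T_g$.* Put $r=z_0-E_F$ and $r'=\alpha_g(r)=z_0-E_{Fg^{-1}}$. If $g\notin F^{-1}F$, then $E_F$ and $E_{Fg^{-1}}$ are orthogonal. Therefore
$$z_0T_g-E_FT_gE_{Fg^{-1}}-E_{Fg^{-1}}T_gE_F=rT_gr+r'T_gr'-rr'T_grr'.$$
By (3.1), the right side has norm at most $3\varphi(r)^{1/2}$.

Together with (2.3), these estimates give
$$\mathbf E_u\|Tu-T^Fu\|_1\le3\varphi(z_0-E_F)^{1/2}.$$
The right side tends to $0$, because $\varphi$ is normal. ∎

### 3.2. Embeddings do not decrease dimension

A *block space* is a finite direct sum $Y=\bigoplus_{i\in I}e_iL^1f_i$, where $e_i,f_i\in A$ are projections. We put
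$$\dim Y=\sum_{i\in I}\tau(e_i)\tau(f_i).$$
The space $Y$ is the range of a diagonal projection $Q\in\mathbb M_I(\mathcal D_0)$ acting on $(L^1)^I$. By ergodicity, $\mathfrak m_g\tau(e_i\sigma_g(f_i))=\tau(e_i)\tau(f_i)$. So $Q$ has non-normalized trace $\dim Y$ in $\mathbb M_I(\mathcal D)$. We give $(L^1)^I$ the $\ell^1$-sum norm and $(L^2)^I$ the $\ell^2$-sum norm.

**Theorem 3.4.** *If a block space $Y$ is isomorphic to a subspace of a block space $Y'$, then $\dim Y\le\dim Y'$.*

We need two lemmas. The first is a change of density.

**Lemma 3.5.** *For $T\in B(L^1)$ and $\varepsilon>0$, there is an operator $S$, bounded on $L^1$ and on $L^2$, with $\|T-S\|_{2\to1}\le\varepsilon$.*

*Proof.* Theorem 2.1 gives $D\in L^1_+$ with
$$|\tau(T(\xi)y)|^2\le\|\xi\|_2^2\,\tau\big(D(y^*y+yy^*)\big)\qquad(\xi\in L^2,\ y\in M).$$
Put $r=1_{[0,K]}(D)$ and $S\xi=rT(\xi)r$. Substituting $ryr$ for $y$ shows that $\|S\|_{2\to2}\le(2K)^{1/2}$.

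If $\|y\|\le1$, then $x=y-ryr$ satisfies $\|x\|\le2$ and $\|x\|_2\le2\tau(1-r)^{1/2}$. Hence $\tau(D(x^*x+xx^*))\to0$ as $K\to\infty$, uniformly in $y$. Take $K$ large. ∎

For $u_1,\dots,u_N\in\Omega$ and independent signs $\varepsilon_i$, put
$$\gamma=N^{-1/2}\sum_{i=1}^N\varepsilon_iu_i.$$
Write $\mathbf E$ for the iterated mean $\mathbf E_{u_1}\cdots\mathbf E_{u_N}\mathbb E$. By (2.2),
$$\mathbf E\|d(\gamma)\|_2^2=\|d\|_{\operatorname{tr}}^2\qquad(d\in\mathcal D_0).\tag{3.2}$$

**Lemma 3.6.** *Let $b\in\mathcal D_0$ with $\|b\|_{\mathcal D}\le1$. For all large $N$, we have $\mathbf E\|b(\gamma)\|_1\ge\frac12\|b\|_{\operatorname{tr}}^3$.*

*Proof.* Let $y$ be a finite sum $\sum a_gu_g$. Left multiplication $L_y$ belongs to $\mathcal D_0$, and $\|L_y\|_{\operatorname{tr}}=\|y\|_2$ by (2.2). The same holds for right multiplication. Hence
$$\mathbf E_u\|y\,b(u)\|_2^2=\|L_yb\|_{\operatorname{tr}}^2\le\|y\|_2^2,\qquad\mathbf E_u\|b(u)\,y\|_2^2\le\|y\|_2^2.\tag{3.3}$$

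The elements $Z_i=b(u_i)$ are such finite sums. Their operator norms are bounded by a constant $K$ that depends only on $b$. Averaging over signs, and using $|\tau(Z_iZ_l^*Z_iZ_l^*)|\le\|Z_iZ_l^*\|_2^2$, we get
$$\mathbb E\|b(\gamma)\|_4^4\le\frac{K^4}{N}+\frac1{N^2}\sum_{i\ne l}\big(\|Z_i^*Z_l\|_2^2+2\|Z_iZ_l^*\|_2^2\big).$$
The norms in the sum are symmetric in $i$ and $l$. Take the mean in the later variable first, using (3.3), and then in the earlier one, using (2.2). Each squared norm has iterated mean at most $1$. So $\mathbf E\|b(\gamma)\|_4^4\le4$ when $N\ge K^4$.

By Hölder's inequality and (3.2),
$$\|b\|_{\operatorname{tr}}^2\le\big(\mathbf E\|b(\gamma)\|_1\big)^{2/3}\big(\mathbf E\|b(\gamma)\|_4^4\big)^{1/3},$$
and the lemma follows. ∎

*Proof of Theorem 3.4.* Write $Y=Q(L^1)^I$ and $Y'=Q'(L^1)^{I'}$, and assume that $\delta=\dim Y-\dim Y'>0$. Let $T:Y\to Y'$ be bounded. We view $T$ as a matrix $T=Q'TQ$ of operators on $L^1$.

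Fix $\varepsilon>0$. Applying Lemma 3.5 to the entries gives a matrix $S=Q'SQ$, bounded on $L^1$ and $L^2$, with $\|T-S\|_{2\to1}\le\varepsilon$.

By Proposition 2.6, $\operatorname{sym}(S)=Q'\operatorname{sym}(S)Q$ is a matrix over $L^2(\mathcal D)$. Its left and right supports are equivalent, so its right support has trace at most $\dim Y'$. Hence there is a projection $P\le Q$ in $\mathbb M_I(\mathcal D)$, of trace at least $\delta$, with $\operatorname{sym}(S)P=0$. Choose $i\in I$ with $\operatorname{tr}(P_{ii})\ge\delta/|I|$.

Approximate the $i$-th column of $P$ using Kaplansky's density theorem, and multiply on the left by $Q$. This gives a column $b=Qb\in\mathcal D_0^I$ such that
$$\|b\|_{\mathcal D}\le1,\qquad\|b_i\|_{\operatorname{tr}}\ge\frac{\delta}{2|I|},\qquad\|\operatorname{sym}(S)b\|_{\operatorname{tr}}\le\varepsilon.$$
Choose $N$ so that Lemma 3.6 applies to $b_i$. The vectors $b(\gamma)$ belong to $Y$, and
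$$\mathbf E\|b(\gamma)\|_1\ge\frac12\Big(\frac{\delta}{2|I|}\Big)^3.\tag{3.4}$$

Now apply Theorem 3.2 to the entries of the column $Sb$. For large $F$, the column $d=(Sb)^F$ satisfies $\mathbf E_u\|Sb(u)-d(u)\|_1\le\varepsilon N^{-1/2}$. Also $\|d\|_{\operatorname{tr}}\le\varepsilon$, by Proposition 2.6. Using (3.2), we obtain
$$\mathbf E\|Tb(\gamma)\|_1\le\varepsilon\,\mathbf E\|b(\gamma)\|_2+\mathbf E\|(Sb-d)(\gamma)\|_1+\mathbf E\|d(\gamma)\|_1\le(2+|I'|^{1/2})\,\varepsilon.$$
The lower bound (3.4) does not depend on $\varepsilon$. So $T$ is not bounded below. ∎

### 3.3. A solitary action

**Theorem 3.7.** *The group $\mathbb F_\infty$ has a free ergodic solitary action.*

Let $X=\mathbb T^2$ with Haar measure, and put
$$s_1=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad s_2=\begin{pmatrix}1&0\\2&1\end{pmatrix}.$$
These matrices freely generate a group $\Gamma_0$, which acts freely and ergodically on $X$. The pair $(\mathbb Z^2\rtimes\Gamma_0,\mathbb Z^2)$ has relative property (T) [Bu91].

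Fix a measure preserving Borel isomorphism $X\cong\{0,1\}^{\mathbb N}$. Through it, the compact group $\mathbb K$ of automorphisms of the rooted binary tree acts on $X$. Our new generators will be Haar random elements of $\mathbb K$, as studied in [AV05].

**Lemma 3.8.** *Let a countable group $\Lambda$ act essentially freely on $X$ by measure preserving Borel bijections. Let $c_1,\dots,c_l\in\mathbb K$ be independent and Haar distributed. Let $g\in\Lambda*\mathbb F_l$, acting on $X$ through $\Lambda$ and the $c_i$. Let $\pi_1,\pi_2:X\to X$ be Borel. Almost surely, the following hold for almost every $x$:*

1. *if $g\ne1$, then $gx\ne x$;*
2. *if $\pi_1(gx)=c_1\pi_2(x)$, then $\pi_2(x)\in(\Lambda*\mathbb F_l)x$.*

*Proof.* Suppose that $c\in\mathbb K$ is Haar distributed conditionally on finitely many values $c(x_i)=y_i$. That is, $c$ is uniform on a coset of the pointwise stabilizer of the $x_i$. The orbit of any other point under this stabilizer is a cylinder set. So if $x\notin\{x_i\}$, then $c(x)$ is uniform on a cylinder. The same is true of $c^{-1}(y)$ if $y\notin\{y_i\}$. Conditioning on the new value gives a law of the same kind.

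By Fubini's theorem, we may fix a point $x$ with a free $\Lambda$-orbit. We compute $gx$ one letter at a time, revealing only the values of the $c_i^{\pm1}$ that are needed.

(1) Write $g=\lambda_rb_r\cdots\lambda_1b_1\lambda_0$ in reduced form, with $b_k\in\{c_i^{\pm1}\}$ and $\lambda_k\in\Lambda$. Put $y_0=x$ and $y_k=b_k\lambda_{k-1}y_{k-1}$. We show by induction that $y_0,\dots,y_k$ almost surely lie in distinct free $\Lambda$-orbits.

If this holds for $k$, the only value revealed so far at a point of $\Lambda y_k$ is $b_k^{-1}(y_k)$, and there is none if $k=0$. The word is reduced, so $b_{k+1}(\lambda_ky_k)$ is a new value. Its law is absolutely continuous, which gives the claim for $k+1$. Assertion (1) follows.

(2) The revealed values determine $\pi_1(gx)$, and they involve only points in the orbit of $x$. If $\pi_2(x)$ is not one of these points, the conditional law of $c_1\pi_2(x)$ has no atoms. ∎

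By compactness, there is $\delta>0$ with the following property:

> (∗) If $\eta$ is a probability measure on $\mathbb R^2$ and $\|s_i\eta-\eta\|\le3\delta$ for $i=1,2$, then $\eta(\{0\})>1/2$.

Indeed, otherwise we could restrict to $\mathbb R^2\setminus\{0\}$, normalize, and pass to a limit on the projective line. This would give a probability measure invariant under two unipotents with different fixed points, which is impossible.

Let $\Lambda\supset\Gamma_0$ be a countable group whose action extends that of $\Gamma_0$. Put $\widetilde X=X\times\mathbb N$. Let $\mathcal R_\Lambda$ be the relation $(x,i)\sim(gx,k)$, for $g\in\Lambda$ and $i,k\in\mathbb N$, with its canonical $\sigma$-finite measure.

A *$\Lambda$-system* consists of the following data:

- a set $W\subset\widetilde X$ of finite positive measure, with normalized measure $\mu_W$;
- a Borel map $\pi:W\to X$;
- absolutely continuous measures $\rho_1,\rho_2$ on $\mathcal R_\Lambda\cap W^2$, each of mass at least $1-\delta$ and with both marginals at most $\mu_W$, such that $\pi(y)=s_i\pi(y')$ for $\rho_i$-almost every $(y,y')$.

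**Lemma 3.9.** *There is a countable family $\Pi(\Lambda)$ of Borel maps $\widetilde X\to X$ with the following property. For every $\Lambda$-system, $\pi$ agrees with a member of $\Pi(\Lambda)$ on a set of $\mu_W$-measure greater than $1/2$.*

*Proof.* Extend each $\pi$ by $0$ outside $W$. Topologize the systems by $L^1$-convergence of $1_W$ and of the densities of the $\rho_i$, together with local convergence in measure of $\pi$. This topology is separable and metrizable. Let $\Pi(\Lambda)$ consist of the maps $\pi$ coming from a countable dense set.

Given a system, approximate it by systems $(W^n,\pi^n,\rho_1^n,\rho_2^n)$ from that set. Let $\eta_n$ be the law of $\pi-\pi^n$ under $\mu_W$. The measure $\rho_i\wedge\rho_i^n$ has mass at least $1-\delta-o(1)$. For almost every $(y,y')$ with respect to it,
$$(\pi-\pi^n)(y)=s_i(\pi-\pi^n)(y').$$
Hence $\|s_i\eta_n-\eta_n\|\le2\delta+o(1)$. Since $\eta_n$ concentrates near $0$, the same estimate holds for its lift to $(-\frac12,\frac12]^2\subset\mathbb R^2$. By (∗), $\eta_n(\{0\})>1/2$ for large $n$. ∎

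*Proof of Theorem 3.7.* Put $\Gamma_n=\Gamma_0*\langle c_1\rangle*\cdots*\langle c_n\rangle$ and $\Gamma=\bigcup_n\Gamma_n\cong\mathbb F_\infty$. We choose the actions of the $c_n$ in $\mathbb K$ so that:

(a) every $g\in\Gamma\setminus\{1\}$ moves almost every point;

(b) for all $n\ge0$, $\pi_0\in\Pi(\Gamma_n)$, $i,k\in\mathbb N$ and $g\in\Gamma$, and for almost every $x$,
$$\pi_0(gx,i)=c_{n+1}\pi_0(x,k)\ \Longrightarrow\ \pi_0(x,k)\in\Gamma x.$$

Each individual requirement can be imposed inside some $\Gamma_l$, and so concerns finitely many generators. We proceed by induction, keeping a countable list of requirements, each of which holds for almost every choice of the remaining generators. The list starts with (a). Once $c_1,\dots,c_n$ are chosen, we add the requirements (b) for $n$. Lemma 3.8 justifies both steps. By Fubini's theorem, almost every $c_{n+1}$ preserves the stated property of the list. In the end every requirement holds.

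The resulting action is free. It is ergodic because $\Gamma_0$ acts ergodically. Let $\theta:M\to p\mathbb M_\ell(M)p$ be as in Definition 3.1.

*Step 1: $\theta(A)$ can be conjugated into $A\,\overline\otimes\,\ell^\infty$.* This is Popa's argument from [Po06a]. By the Haagerup property [Ha79], there are positive definite functions in $c_0(\Gamma)$ that converge pointwise to $1$. By relative property (T), the associated multipliers on $\mathbb M_\ell(M)$ converge to the identity in $\|\cdot\|_2$, uniformly on $\theta(\mathbb Z^2)$. Here $\mathbb Z^2\subset\mathcal U(A)$ is the group of characters of $X$.

So the unitaries in $\theta(\mathbb Z^2)$ can be approximated uniformly by elements with Fourier support in a fixed finite subset of $\Gamma$. The same then holds for $\theta(\mathbb Z^2)p'$, for any nonzero projection $p'\le p$ commuting with $\theta(A)$.

Popa's intertwining criterion [Po06b, Theorem 2.1 and Corollary 2.3] now gives a projection $f\in A$, a normal $*$-homomorphism $\psi:A\to Af$, and a nonzero partial isometry $v\in p'\mathbb M_{\ell,1}(M)f$ with $\theta(a)v=v\psi(a)$. The projection $v^*v$ lies in $\psi(A)'\cap fMf$, in which $Af$ is maximal abelian. Every projection in a finite von Neumann algebra is equivalent to one in a given maximal abelian subalgebra [Kad84]. So we may assume that $v^*v\in A$.

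By maximality, we find such partial isometries $v_k$ with $\sum_kv_kv_k^*=p$. Write $v_k^*v_k=1_{W_k}$, and put $W=\bigsqcup_kW_k\times\{k\}$. This set has finite measure, and there is a Borel map $\pi:W\to X$ with
$$\theta(a)v_k=v_k\,\big(a\circ\pi(\cdot,k)\big)\qquad(a\in A).$$

*Step 2: $\pi$ is partly inner.* The matrix $w_g=[v_i^*\theta(u_g)v_k]$ is a unitary in $1_W(M\,\overline\otimes\,B(\ell^2))1_W$. View it as a function on $\mathcal R_\Gamma\cap W^2$. After normalization, $|w_g|^2$ is the density of a probability measure $\rho_g$ whose two marginals equal $\mu_W$. Covariance gives $\pi(y)=g\pi(y')$ for $\rho_g$-almost every $(y,y')$.

For large $n$, restricting $\rho_{s_1}$ and $\rho_{s_2}$ to $\mathcal R_{\Gamma_n}$ gives a $\Gamma_n$-system. By Lemma 3.9, $\pi$ agrees with some $\pi_0\in\Pi(\Gamma_n)$ on a set $W_0\subset W$ with $\mu_W(W_0)>1/2$. Hence $\rho_{c_{n+1}}(W_0\times W_0)>0$.

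It follows that, for some $g,i,k$, a set of points $x$ of positive measure satisfies
$$(x,k)\in W_0,\qquad\pi_0(gx,i)=c_{n+1}\pi_0(x,k).$$
By (b), there are $t\in\Gamma$ and a non-null set $Z\subset W_k$ on which $\pi(x,k)=tx$. Then $v=v_k1_Zu_t^*$ is nonzero, and $\theta(a)v=va$ for all $a\in A$. ∎

### 3.4. Proof of Theorem 1.1

Take the action given by Theorem 3.7. Given $t>0$, choose an integer $\ell\ge t$ and a projection $e\in A$ with $\tau(e)=t/\ell$. Then $M^t\cong\mathbb M_\ell(eMe)$. So $L^1(M^t)$ is isomorphic to the block space $(eL^1e)^{\ell^2}$, which has dimension $t^2$.

By Theorem 3.4, an embedding of $L^1(M^s)$ into $L^1(M^t)$ forces $s\le t$. Conversely, if $s\le t$, then $M^s$ is a corner of $M^t$, and this gives an embedding.

Part (1) follows from Theorem 3.4, since $L^1\oplus L^1$ has dimension $2$. For (2), write $L^1=eL^1\oplus(1-e)L^1$ with $e\in A$ of trace $1/2$. Both summands have dimension $1/2$. For (3), the preadjoint of a normal surjection $M^s\to M^t$ embeds $L^1(M^t)$ into $L^1(M^s)$. ∎

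## 4. Further remarks and open problems

### 4.1. Other values of $p$

For our factor $M$, Theorem 1.1 fails in $L^p$ whenever $1<p<\infty$. Indeed, $M$ is the free product, amalgamated over $A$, of $A\rtimes\Gamma_0$ and the algebras $A\rtimes\langle c_i\rangle$. Let $H_i$ be the projection onto the reduced words that begin in $A\rtimes\langle c_i\rangle$. Mei and Ricard [MR17] proved that $H_i$ is bounded on $L^p$. The map
$$(\xi,\eta)\mapsto u_{c_1}(1-H_1)\xi+u_{c_2}H_1\xi+u_{c_3}(1-H_3)\eta+u_{c_4}H_3\eta$$
embeds $L^p\oplus L^p$ into $L^p$, because its four terms lie in the ranges of $H_1,\dots,H_4$. Our methods do not decide whether, for $1<p<\infty$ and $p\ne2$, some other II₁ factor has an $L^p$-space that does not contain its square.

### 4.2. The algebra itself

Theorem 1.1(3) concerns normal maps only. It does not decide whether $M$ and $M\oplus M$ are isomorphic as Banach spaces. Non-normal maps can behave very differently: Pisier [Pi21] showed that the free group factors are isomorphic to $B(\ell^2)$ as Banach spaces.

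### 4.3. Other groups

We used that $\Gamma$ is a free group only in Lemma 3.3. Theorems 3.2 and 3.4 hold for every free ergodic action of a countably infinite group that satisfies the conclusion of that lemma. A Cartan subalgebra, on the other hand, is used throughout. It would be interesting to know whether the Fourier algebra of $\mathrm{SL}_3(\mathbb Z)$ contains its square.
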